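\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\cutint{{\int \!\!\!\!\!\! -}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\Hi{{\mathcal H}_\infty}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{A short proof of the spectral characterization of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of Connes' reconstruction theorem: the algebra of a commutative spectral triple satisfying his first five conditions is the algebra of smooth functions on a compact oriented manifold. An energy estimate replaces the theory of dissipative derivations, and a compactness argument replaces spectral multiplicity and the Voiculescu obstruction. The two supplementary hypotheses of the original proof, strong regularity and antisymmetry of the orientation cycle, are not needed.
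\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Co96} Connes asked whether manifolds can be recognized among commutative spectral triples by a short list of operator theoretic conditions. Let $p\geq1$ be an integer, $D$ a self-adjoint operator in a Hilbert space $\cH$, and $\cA$ a commutative $*$-algebra of bounded operators in $\cH$ containing the identity. Put $\Hi=\bigcap_m\Dom D^m$. Let $\delta(T)=[|D|,T]$, defined for bounded $T$ which preserve $\Dom D$ and have a bounded commutator with $|D|$, and call $T$ \emph{regular} if $T\in\bigcap_m\Dom\delta^m$. In the form given in \cite[\S2]{Co13}, the five conditions are the following.

\begin{enumerate}
\item \emph{Dimension.} The singular values of $(D+i)^{-1}$ satisfy $\mu_k=O(k^{-1/p})$.
\item \emph{Order one.} The commutators $[D,a]$, $a\in\cA$, commute with $\cA$.
\item \emph{Regularity.} The operators $a$ and $[D,a]$ are regular for all $a\in\cA$.
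\item \emph{Orientability.} For some Hochschild cycle $c=\sum a^0\otimes\dots\otimes a^p\in Z_p(\cA,\cA)$, the operator $\gamma=\sum a^0[D,a^1]\cdots[D,a^p]$ equals $1$ if $p$ is odd, and is a self-adjoint involution anticommuting with $D$ if $p$ is even.
\item \emph{Finiteness and absolute continuity.} As an $\cA$-module, $\Hi=e\cA^n$ for a projection $e=e^*\in M_n(\cA)$, and the pairing $(\xi|\zeta)=\sum_k\xi_k^*\zeta_k$ satisfies
\[
\langle\xi,a\zeta\rangle=\cutint a\,(\xi|\zeta)\,|D|^{-p}\qquad(a\in\cA,\ \xi,\zeta\in\Hi),
\]
where the bar denotes a Dixmier trace.
\end{enumerate}

After an attempt by Rennie and V\'arilly \cite{RV}, Connes proved \cite[Theorems 1.1 and 11.3]{Co13} that $\cA=C^\infty(X)$ for a compact oriented manifold $X$, under two further hypotheses. One is \emph{strong regularity}: every $\cA$-endomorphism of $\Hi$ is regular. The other is that $c$ is antisymmetric in its last $p$ entries. Whether they can be dropped is left open in \cite[\S\S12.4, 12.5]{Co13}. That proof is the only complete one known to us, and later work such as \cite{Ca} uses it as an input. It integrates derivations by means of dissipativity, a computation of the symbol of $|D|$ and the Hille--Yosida theorem. It then controls the fibers of the tentative charts through spectral multiplicity, a localized $\mathcal L^{(p,1)}$ estimate, heat asymptotics for the Dixmier trace and a theorem of Voiculescu \cite{Vo}.

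We use none of these tools, and we obtain the theorem without the two further hypotheses.

\begin{thm}\label{main}
Let $(\cA,\cH,D)$ be a spectral triple with $\cA$ commutative, satisfying conditions {\rm(1)--(5)}. Then there is a compact oriented smooth manifold $X$ of dimension $p$ such that $\cA=C^\infty(X)$.
\end{thm}

The space $X$ is the spectrum of $\cA$. The proof has three steps.
\begin{enumerate}
\item[a)] Testing $D$ on plane waves shows that at most $p$ vector fields can be independent at a point (\S\ref{sdim}). The cycle provides exactly $p$, together with functions $x^1,\dots,x^p$. Cramer's rule, with $D$ placed in one column, expresses the fields $\partial/\partial x^j$ in terms of $D$ and regular operators (\S\ref{scramer}).
\item[b)] An energy estimate integrates these fields in $\Hi$, and Gronwall's lemma shows that the resulting unitaries normalize $\cA$ (\S\ref{sflow}).
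\item[c)] Averaging over the flows sends bounded families of functions to locally equicontinuous ones. But two points with the same coordinates are separated by such an average. Hence $x$ is locally injective (\S\ref{sinj}).
\end{enumerate}
The proof is completed in \S\ref{srec}. It relies only on textbook analysis, and no result of \cite{Co13} or \cite{RV} is assumed. In \S\ref{sfinal} we also recover the Riemannian metric and the spin$^c$ variant \cite[Theorem 1.2]{Co13}.

Several ideas are borrowed. The choice of charts among the entries of $c$ comes from \cite{Co96}. From \cite{Co13} we take the derivations $i(\xi|[D,a]\xi)$, the compressions of $D$ by rank one endomorphisms, the multiple commutators, and the use of flows to obtain openness and smoothness. An average over flows also appears there, in the proof of absolute continuity. Lemma \ref{basic} collects facts from \cite{Re,RV,Co13}, which we reprove. Proposition \ref{dim} combines integration by parts as in Malliavin's lemma \cite{Ma} with the classical use of plane waves for eigenvalue bounds (cf.\ \cite{Kr}). Lemma \ref{energy} is a Galerkin version of Nelson's commutator theorem \cite{Ne,FL}. Proposition \ref{flow} uses the standard uniqueness argument for the continuity equation (cf.\ \cite{DL}, and \cite{AT} for abstract derivations). Lemma \ref{antisym} is a case of the graded commutativity of the cup product \cite{Ge}.

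\section{Preliminaries}\label{sprel}

Conditions (1)--(5) are in force throughout. Let $X$ be the spectrum of the norm closure of $\cA$, so that $\cA$ is a dense subalgebra of $C(X)$. The functional $a\mapsto\cutint a|D|^{-p}$ on $C(X)$ is positive, hence given by a finite measure $\lambda$. This is all we need to know about the Dixmier trace. By condition (5),
\[
\langle\xi,\zeta\rangle=\int(\xi|\zeta)\,d\lambda\qquad(\xi,\zeta\in\Hi),
\]
so $\cH=eL^2(X,\lambda)^n$, with $C(X)$ acting by multiplication. The rank of $e$ is locally constant and the action of $C(X)$ is faithful. Hence $\lambda$ has full support and $S_\chi=e(\chi)\C^n$ is nonzero for every $\chi\in X$.

The columns $\theta_1,\dots,\theta_n$ of $e$ span each $S_\chi$, and $\zeta=\sum_k(\theta_k|\zeta)\theta_k$ for $\zeta\in\Hi$. The function $\tau=\sum_k(\theta_k|\theta_k)$ is the rank of $e$. It takes its values in $\{1,\dots,n\}$, so $\tau^{-1/2}$ is a polynomial in $\tau$. Thus the vectors $\eta_k=\tau^{-1/2}\theta_k$ lie in $\Hi$, and
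\begin{equation}\label{unit}
f=\sum_k(\eta_k|f\eta_k)\qquad(f\in C(X)).
\end{equation}

An $\cA$-endomorphism $T$ of $\Hi$ is a matrix in $eM_n(\cA)e$, and so has a value $T(\chi)$ acting in $S_\chi$. By condition (2) this applies to
\[
da:=i[D,a]\qquad(a\in\cA).
\]
For real $a$, the operator $da(\chi)$ is self-adjoint. The matrix entries of $a\mapsto da$ are derivations of $\cA$.

Put $\Lambda=1+|D|$ and $\|\xi\|_m=\|\Lambda^m\xi\|$. These norms make $\Hi$ a Fr\'echet space. Its bounded subsets are relatively compact, because $\Lambda^{-1}$ is compact.

\begin{lem}\label{basic}
{\rm(a)} The inclusion $\Hi\subset C(X)^n$ is continuous.

{\rm(b)} If $f\in C(X)$ and $f\Hi\subset\Hi$, then $f\in\cA$.

{\rm(c)} If $x^1,\dots,x^q\in\cA$ are real and $F\in C^\infty(\R^q)$, then $F(x^1,\dots,x^q)\in\cA$.
\end{lem}

\begin{proof}
(a) Both spaces embed continuously in $L^2(X,\lambda)^n$, so the closed graph theorem applies.

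(b) This follows from \eqref{unit}.

(c) Let $y\in\cA$ be real and $\xi\in\Hi$. By condition (2), $Dy^k\xi=y^kD\xi+ky^{k-1}[D,y]\xi$. Since $D$ is closed, summing the exponential series gives $De^{iy}\xi=e^{iy}(D+dy)\xi$. As $(D+dy)\xi\in\Hi$, we can iterate:
\begin{equation}\label{gauge}
e^{iy}\xi\in\Hi,\qquad D^me^{iy}\xi=e^{iy}(D+dy)^m\xi .
\end{equation}
So $s\mapsto e^{is\cdot x}\xi$ is a continuous map $\R^q\to\Hi$, of polynomial growth in each norm. We may assume that $F$ has compact support. Then $F(x)\xi=(2\pi)^{-q}\int\hat F(s)e^{is\cdot x}\xi\,ds$ converges in $\Hi$, and (b) applies.
\end{proof}

We use the following consequences of (c) without comment. Given two disjoint compact subsets of $X$, some $\varphi\in\cA$ with $0\le\varphi\le1$ equals $1$ near the first and $0$ near the second: approximate a continuous separating function by a real element of $\cA$, and compose with a smooth function. Hence $\cA$ contains partitions of unity. Every derivation $v$ of $\cA$ is local: if $a=0$ near $\chi$, choose $\varphi$ with $\varphi a=0$ and $\varphi(\chi)=1$ to get $v(a)(\chi)=0$. Finally $v(F(y))=F'(y)v(y)$ for real $y\in\cA$ and smooth $F$. To check this at $\chi$, write $F(s)=F(s_0)+(s-s_0)G(s)$ with $s_0=y(\chi)$ and $G$ smooth.

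\section{Vector fields and the dimension bound}\label{sdim}

\begin{defn}
A map $v:\cA\to\cA$ is a \emph{vector field} if there is a skew-symmetric operator $L:\Hi\to\Hi$ such that $[L,a]=v(a)$ for all $a\in\cA$. We then say that $L$ \emph{implements} $v$.
\end{defn}

A vector field is a derivation and commutes with complex conjugation. Sums of vector fields are vector fields. So is $bv$ for real $b\in\cA$, since it is implemented by $\frac12(bL+Lb)$.

\begin{lem}\label{fields}
{\rm(a)} For every vector field $v$ there is $h_v\in\cA$ such that
\[
\int v(a)\,d\lambda=-\int h_v\,a\,d\lambda\qquad(a\in\cA).
\]

{\rm(b)} For every $\xi\in\Hi$, the map $v_\xi(a)=(\xi|da\,\xi)$ is a vector field.

{\rm(c)} Let $x^1,\dots,x^q\in\cA$ be real, and let $v_1,\dots,v_q$ be vector fields such that $\det(v_jx^k)$ does not vanish at $\chi$. Then there are vector fields $\partial_1,\dots,\partial_q$ with $\partial_jx^k=\delta_{jk}$ near $\chi$.
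\end{lem}

\begin{proof}
(a) By \eqref{unit}, $\int v(a)\,d\lambda=\sum_k\langle\eta_k,[L,a]\eta_k\rangle$. So we can take $h_v=\sum_k\big((L\eta_k|\eta_k)+(\eta_k|L\eta_k)\big)$.

(b) The endomorphism $R_k\zeta=(\theta_k|\zeta)\xi$ has adjoint $R_k^*\zeta=(\xi|\zeta)\theta_k$. The operator $L=i\sum_kR_k^*DR_k$ is skew-symmetric, and
\[
[L,a]\zeta=\sum_kR_k^*\,da\,R_k\zeta=(\xi|da\,\xi)\sum_k(\theta_k|\zeta)\theta_k=v_\xi(a)\zeta .
\]

(c) By Lemma \ref{basic}(c), the entries of the inverse of the matrix $(v_jx^k)$ agree near $\chi$ with real elements $b_{jl}\in\cA$. Take $\partial_j=\sum_lb_{jl}v_l$.
\end{proof}

\begin{prop}\label{dim}
Under the hypothesis of Lemma \ref{fields}{\rm(c)}, one has $q\le p$.
\end{prop}

\begin{proof}
Let $\partial_jx^k=\delta_{jk}$ on an open set $U\ni\chi$. Choose a unit vector $\xi\in\Hi$ supported in $U$, and put $\xi_\nu=e^{i\nu\cdot x}\xi$ for $\nu\in\Z^q$. If $u\in\cA$ is supported in $U$, Lemma \ref{fields}(a) applied to $e^{i\nu\cdot x}u$ gives
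\[
i\nu_j\int e^{i\nu\cdot x}u\,d\lambda=-\int e^{i\nu\cdot x}(\partial_ju+h_{\partial_j}u)\,d\lambda ,
\]
and $\partial_ju+h_{\partial_j}u$ is again supported in $U$. By iteration, $g(\nu)=\int e^{i\nu\cdot x}(\xi|\xi)\,d\lambda$ is rapidly decreasing. The Gram matrix $\langle\xi_\mu,\xi_\nu\rangle=g(\nu-\mu)$ is therefore bounded on $\ell^2(\Z^q)$, by $B=\sum_\nu|g(\nu)|$. Equivalently,
\[
\sum_\nu|\langle\xi_\nu,\zeta\rangle|^2\le B\|\zeta\|^2\qquad(\zeta\in\cH).
\]
Applying this to an orthonormal basis of eigenvectors of $\Lambda$, we obtain from condition (1)
\[
\sum_\nu\langle\xi_\nu,\Lambda^{-p-1}\xi_\nu\rangle\le B\Tr\Lambda^{-p-1}<\infty .
\]
On the other hand $\|\Lambda\xi_\nu\|\le C(1+|\nu|)$ by \eqref{gauge}, so Jensen's inequality gives
\[
\langle\xi_\nu,\Lambda^{-p-1}\xi_\nu\rangle\ge\langle\xi_\nu,\Lambda\xi_\nu\rangle^{-p-1}\ge C^{-p-1}(1+|\nu|)^{-p-1}.
\]
Thus $\sum_{\nu\in\Z^q}(1+|\nu|)^{-p-1}$ converges, which forces $q\le p$.
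\end{proof}

\section{Jacobian and Cramer's rule}\label{scramer}

For operators $T_1,\dots,T_p$ in $\Hi$ we write
\[
[T_1,\dots,T_p]=\sum_\beta\epsilon(\beta)\,T_{\beta(1)}\cdots T_{\beta(p)},
\]
where $\beta$ runs over all permutations. This expression is multilinear and alternating. When $c$ is antisymmetric, as in \cite{Co13}, the next lemma is immediate.

\begin{lem}\label{antisym}
There are finitely many $a_\alpha^j\in\cA$, real for $j\geq1$, such that
\begin{equation}\label{gam}
\gamma=\sum_\alpha a^0_\alpha\,[da^1_\alpha,\dots,da^p_\alpha].
\end{equation}
\end{lem}

\begin{proof}
By multilinearity it is enough to show that $\gamma$ does not change when $c$ is antisymmetrized in its last $p$ entries. Write $da=\sum_jw_j(a)\Gamma_j$, where the $\Gamma_j$ are the matrix units of $M_n(\C)$ and the $w_j$ are derivations of $\cA$. Then
\[
i^p\gamma=\sum_Jc_J\,\Gamma_{j_1}\cdots\Gamma_{j_p},\qquad c_J=\sum a^0w_{j_1}(a^1)\cdots w_{j_p}(a^p).
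\]
We need to show that $c_J$ is antisymmetric in $J=(j_1,\dots,j_p)$. Let $J'$ be obtained by exchanging $j_r$ and $j_{r+1}$. Apply to the Hochschild boundary of $c$, which is zero, the map
\[
a^0\otimes\dots\otimes a^{p-1}\mapsto a^0\,w_{j_1}(a^1)\cdots(w_{j_r}\circ w_{j_{r+1}})(a^r)\cdots w_{j_p}(a^{p-1}).
\]
Expand by the Leibniz rule and the identity
\[
ww'(ab)=ww'(a)\,b+a\,ww'(b)+w(a)w'(b)+w'(a)w(b).
\]
The terms in which one of $a^1,\dots,a^p$ is not differentiated cancel in pairs. What remains is $(-1)^r(c_J+c_{J'})=0$.
\end{proof}

We call an operator in $\Hi$ \emph{of first order} if it is a finite sum $\sum_rA_rDB_r$ with all $A_r$ and $B_r$ regular.

\begin{prop}\label{frame}
For every $\chi\in X$ there are an open set $U\ni\chi$, real elements $x^1,\dots,x^p\in\cA$ and vector fields $\partial_1,\dots,\partial_p$ with the following properties.
\begin{enumerate}
\item[(a)] $\partial_jx^k=\delta_{jk}$ on $U$.
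\item[(b)] For every vector field $v$ and every $a\in\cA$, one has on $U$
\[
v(a)=\sum_jv(x^j)\,\partial_ja,\qquad da=\sum_j\partial_ja\;dx^j .
\]
\item[(c)] $\gamma=\rho\,\Omega$ on $U$, where $\Omega=[dx^1,\dots,dx^p]$ and $\rho=\sum_\alpha a^0_\alpha\det(\partial_ja^k_\alpha)$.
\item[(d)] Each $\partial_j$ is implemented by an operator $L_j$ of first order.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Since $\gamma^2=1$ and $S_\chi\ne0$, some term of \eqref{gam} is nonzero at $\chi$. Take $x^j=a_\alpha^j$ for this term. The operators $dx^j(\chi)$ are then linearly independent. An operator in $S_\chi$ is determined by its quadratic form, so the vectors $\big(v_\xi x^k(\chi)\big)_k$, $\xi\in\Hi$, span $\R^p$. Lemma \ref{fields}(c) now provides $U$ and the $\partial_j$.

(b) The vector field $w=v-\sum_jv(x^j)\partial_j$ kills each $x^k$ on $U$. Suppose that $w(a)(\kappa)\ne0$ for some real $a$ and some $\kappa\in U$. Then the fields $\partial_1,\dots,\partial_p,w$ and the functions $x^1,\dots,x^p,a$ have nonzero Jacobian at $\kappa$, contradicting Proposition \ref{dim}. This proves the first formula. Applied to all the $v_\xi$, it gives the second.

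(c) Substitute the second formula of (b) in \eqref{gam}.

(d) Choose a real $\varphi\in\cA$, supported in $U$ and equal to $1$ near $\chi$. Put
\[
M_j=\varphi\rho\gamma\,[dx^1,\dots,dx^{j-1},\,iD,\,dx^{j+1},\dots,dx^p].
\]
All factors other than $D$ lie in the $*$-algebra generated by $\cA$ and $d\cA$, whose elements are regular. So $M_j$ and its formal adjoint $M_j^*$ are of first order. These factors also commute with $\cA$, so taking the commutator of $M_j$ with $a\in\cA$ just replaces $iD$ by $da$. By (b) and (c),
\[
[M_j,a]=\varphi\rho\gamma\,(\partial_ja)\,\Omega=\varphi\,(\partial_ja)\,\gamma^2=\varphi\,\partial_ja .
\]
It follows that $[M_j^*,a]=-[M_j,\bar a]^*=-\varphi\,\partial_ja$. Hence $L_j=\frac12(M_j-M_j^*)$ implements $\varphi\partial_j$. Replace $\partial_j$ by $\varphi\partial_j$, and shrink $U$ so that $\varphi=1$ on $U$.
\end{proof}

\section{Exponentiation of vector fields}\label{sflow}

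\begin{lem}\label{energy}
Let $L$ be skew-symmetric and of first order. Then $L$ is continuous on $\Hi$, and there is a one-parameter unitary group $e^{tL}$ preserving $\Hi$ such that, for $\xi\in\Hi$,
\[
\|e^{tL}\xi\|_m\le e^{C_m|t|}\|\xi\|_m,\qquad \frac{d}{dt}e^{tL}\xi=Le^{tL}\xi=e^{tL}L\xi\quad\text{in }\Hi .
\]
\end{lem}

\begin{proof}
If $T$ is regular, so is $\delta(T)$, and $\Lambda T=T\Lambda+\delta(T)$ on $\Dom\Lambda$. By induction on $m$, every regular operator maps $\Dom\Lambda^m$ boundedly into itself. So every operator $L'$ of first order satisfies $\|L'\xi\|_m\le C\|\xi\|_{m+1}$, with $C$ depending on $L'$ and $m$. Now $[\Lambda,L]$ is of first order, because $[\Lambda,ADB]=\delta(A)DB+AD\delta(B)$. Writing $[\Lambda^m,L]=\sum_{j<m}\Lambda^j[\Lambda,L]\Lambda^{m-1-j}$ and using the skew-symmetry of $L$, we get
\begin{equation}\label{en}
\big|\mathrm{Re}\,\langle\Lambda^m\zeta,\Lambda^mL\zeta\rangle\big|=\big|\mathrm{Re}\,\langle\Lambda^m\zeta,[\Lambda^m,L]\zeta\rangle\big|\le C_m\|\zeta\|_m^2\qquad(\zeta\in\Hi).
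\end{equation}

Let $P_N=1_{[0,N]}(\Lambda)$, a projection of finite rank, and put $\xi_N(t)=\exp(tP_NLP_N)\xi$. Applying \eqref{en} to $\zeta=P_N\xi_N(t)$ gives
\[
\Big|\frac d{dt}\|\xi_N(t)\|_m^2\Big|\le2C_m\|\xi_N(t)\|_m^2,\qquad\text{hence}\quad\|\xi_N(t)\|_m\le e^{C_m|t|}\|\xi\|_m .
\]
Thus the $\xi_N$ and their derivatives are bounded in $\Hi$, locally uniformly in $t$. By Ascoli's theorem a subsequence converges in $\Hi$, locally uniformly in $t$. The limit obeys the same bounds and satisfies $\xi(t)=\xi+\int_0^tL\xi(s)\,ds$.

Any solution of $\dot\xi=L\xi$ in $\Hi$ has constant norm in $\cH$, so solutions are unique. Hence $e^{tL}\xi:=\xi(t)$ defines a group of linear isometries of $\Hi$, which extend to unitaries of $\cH$. Differentiating the group law gives $Le^{tL}\xi=e^{tL}L\xi$.
\end{proof}

\begin{prop}\label{flow}
Let $v$ be a vector field implemented by an operator $L$ of first order. Then $a\mapsto e^{tL}ae^{-tL}$ is a one-parameter group of $*$-automorphisms of $\cA$.
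\end{prop}

\begin{proof}
Fix $\xi,\zeta\in\Hi$, let $g=(\xi|\zeta)$, and put
\[
u_t=(e^{tL}\xi\,|\,e^{tL}\zeta)-\sum_k(e^{tL}\bar g\eta_k\,|\,e^{tL}\eta_k)\ \in\cA .
\]
Then $u_0=0$, and $t\mapsto u_t$ is of class $C^1$ in $C(X)$ by Lemma \ref{basic}(a). For $b\in\cA$ and $\xi',\zeta'\in\Hi$ we have $\langle L\xi',b\zeta'\rangle+\langle\xi',bL\zeta'\rangle=-\langle\xi',v(b)\zeta'\rangle$. Therefore
\[
\int b\,\dot u_t\,d\lambda=-\int v(b)\,u_t\,d\lambda .
\]
Taking $b=\bar u_t$ and using Lemma \ref{fields}(a), we find
\[
\frac d{dt}\int|u_t|^2d\lambda=-\int v(|u_t|^2)\,d\lambda=\int h_v|u_t|^2d\lambda .
\]
By Gronwall's lemma, $u_t=0$ for all $t$.

Now let $a\in\cA$, $T=e^{-tL}ae^{tL}$ and $a'=\sum_k(\eta_k|T\eta_k)\in\cA$. The equality $\int au_t\,d\lambda=0$ reads
\[
\langle\xi,T\zeta\rangle=\sum_k\langle\bar g\eta_k,T\eta_k\rangle=\int g\,a'\,d\lambda=\langle\xi,a'\zeta\rangle .
\]
Since $\xi$ and $\zeta$ are arbitrary, $T=a'\in\cA$.
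\end{proof}

\section{Local injectivity}\label{sinj}

Fix $\chi\in X$, and take $U$, $x=(x^1,\dots,x^p)$, $\partial_j$ and $L_j$ from Proposition \ref{frame}. For $t\in\R^p$ define an automorphism $\sigma_t$ of $\cA$ by
\[
\sigma_t(a)=e^{t_1L_1}\cdots e^{t_pL_p}\;a\;e^{-t_pL_p}\cdots e^{-t_1L_1}.
\]
It is isometric, so $\sigma_t(a)=a\circ\Phi_t$ for a homeomorphism $\Phi_t$ of $X$. By Lemma \ref{energy} and the product rule, $t\mapsto\sigma_t(a)\xi$ is a smooth map into $\Hi$ for each $\xi\in\Hi$. By \eqref{unit} and Lemma \ref{basic}(a), $t\mapsto\sigma_t(a)$ is then smooth into $C(X)$. In particular $\Phi_t(\kappa)$ is jointly continuous in $(t,\kappa)$. Choose an open set $V\ni\chi$ and a cube $Q=(-\varepsilon,\varepsilon)^p$ such that $\Phi_t(V)\subset U$ for all $t\in Q$.

\begin{lem}\label{transl}
For $t\in Q$ and $a\in\cA$, one has on $V$
\[
x\circ\Phi_t=x+t,\qquad \partial_j\,\sigma_t(a)=\frac{\partial}{\partial t_j}\sigma_t(a).
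\]
\end{lem}

\begin{proof}
When $t_{j+1}=\dots=t_p=0$ we have $\frac{\partial}{\partial t_j}\sigma_t(x^k)=\sigma_t(\partial_jx^k)$, which equals $\delta_{jk}$ on $V$. Varying $t_1,\dots,t_p$ one after the other gives the first formula.

For general $t$ we have $\frac{\partial}{\partial t_j}\sigma_t(a)=w(\sigma_t(a))$, where $w$ is the vector field implemented by the conjugate of $L_j$ by the unitary $e^{t_1L_1}\cdots e^{t_{j-1}L_{j-1}}$. Take $a=x^k$. Since $\sigma_t(x^k)=x^k+t_k$ on $V$ and $w$ is local, $w(x^k)=\delta_{jk}$ on $V$. By Proposition \ref{frame}(b), $w=\partial_j$ on $V$.
\end{proof}

For a word $I=(j_1,\dots,j_m)$, possibly empty, we write $\partial_I=\partial_{j_1}\cdots\partial_{j_m}$.

\begin{lem}\label{compact}
Let $\cB\subset\cA$ be a set of functions supported in $U$, such that $\sup_{b\in\cB}\|\partial_Ib\|_\infty<\infty$ for every $I$. Then $\cB$ is equicontinuous.
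\end{lem}

\begin{proof}
Let $b\in\cA$ be supported in $U$, and let $\xi\in\Hi$. By Proposition \ref{frame}(b) and locality,
\[
D(b\xi)=b\,D\xi-i\sum_j(\partial_jb)\,dx^j\xi ,
\]
and the $\partial_jb$ are again supported in $U$. By induction, $D^m(b\xi)=\sum_{|I|\le m}(\partial_Ib)\,\xi_{m,I}$ with vectors $\xi_{m,I}\in\Hi$ that do not depend on $b$. So each set $\cB\eta_k$ is bounded, hence relatively compact, in $\Hi$. By \eqref{unit} and Lemma \ref{basic}(a), $\cB$ is relatively compact in $C(X)$, and therefore equicontinuous.
\end{proof}

\begin{prop}\label{inj}
The map $x$ is injective on an open neighborhood $W\subset V$ of $\chi$.
\end{prop}

\begin{proof}
For $f\in C_c^\infty(Q)$ and $a\in\cA$ put
\[
K_fa=\int f(t)\,\sigma_t(a)\,dt .
\]
When applied to a vector of $\Hi$, this integral converges in $\Hi$. So $K_fa\in\cA$ by Lemma \ref{basic}(b). Since $L_j$ is continuous on $\Hi$, we may take $\partial_j=[L_j,\cdot\,]$ under the integral sign. Lemma \ref{transl} and an integration by parts in $t_j$ then give $\partial_jK_fa=-K_{\partial f/\partial t_j}\,a$ on $V$. Iterating, we get
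\[
|\partial_IK_fa|\le C_{I,f}\,\|a\|_\infty\quad\text{on }V .
\]
Fix $f$ with $\int f=1$, and $\psi\in\cA$ supported in $V$ and equal to $1$ near $\chi$. Lemma \ref{compact} applies to $\cB=\{\psi K_fa:\|a\|_\infty\le1\}$. Hence $\chi$ has an open neighborhood $W\subset V$ such that
\begin{equation}\label{osc}
|K_fa(\kappa)-K_fa(\kappa')|<1\qquad(\kappa,\kappa'\in W,\ \|a\|_\infty\le1).
\end{equation}

Suppose that $\kappa\neq\kappa'$ lie in $W$ and $x(\kappa)=x(\kappa')$. The compact sets
\[
\{\Phi_t(\kappa):t\in\supp f\}\quad\text{and}\quad\{\Phi_t(\kappa'):t\in\supp f\}
\]
are disjoint. Indeed, $\Phi_t(\kappa)=\Phi_{t'}(\kappa')$ would give $t=t'$ by Lemma \ref{transl}, and then $\kappa=\kappa'$. Choose $a\in\cA$ with $0\le a\le1$, equal to $1$ on the first set and to $0$ on the second. Then $K_fa(\kappa)=1$ and $K_fa(\kappa')=0$, contradicting \eqref{osc}.
\end{proof}

\section{The reconstruction theorem}\label{srec}

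\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi\in X$, and let $x$ and $W$ be as in Proposition \ref{inj}. For $\kappa\in W$ and small $t$, the point $\Phi_t(\kappa)$ lies in $W$ and has coordinates $x(\kappa)+t$. Hence $x(W)$ is open, and the inverse of $x|_W$ is given near $x(\kappa)$ by the continuous map $x(\kappa)+t\mapsto\Phi_t(\kappa)$. So $x|_W$ is a homeomorphism onto an open subset of $\R^p$. Moreover, for $a\in\cA$,
\[
\big(a\circ(x|_W)^{-1}\big)(x(\kappa)+t)=\sigma_t(a)(\kappa)
\]
is a smooth function of $t$. Thus every element of $\cA$ is smooth in this chart, and $\partial_j=\partial/\partial x^j$ on $W$.

The coordinates of each such chart belong to $\cA$, so the changes of chart are smooth. The compact Hausdorff space $X$ is therefore a smooth $p$-dimensional manifold, and $\cA\subset C^\infty(X)$.

Conversely, let $g\in C^\infty(X)$. Take a finite partition of unity $\psi_l\in\cA$ subordinate to charts $(W_l,x_l)$. On $\supp\psi_l$ we have $g=G_l(x_l)$ for some $G_l\in C^\infty(\R^p)$. Hence $g=\sum_l\psi_l\,G_l(x_l)$, which lies in $\cA$ by Lemma \ref{basic}(c).

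It remains to orient $X$. Write $\mathrm d_X$ for the exterior derivative. The $p$-form
\[
\omega=\sum_\alpha a^0_\alpha\;\mathrm d_Xa^1_\alpha\wedge\dots\wedge\mathrm d_Xa^p_\alpha
\]
equals $\rho\;\mathrm d_Xx^1\wedge\dots\wedge\mathrm d_Xx^p$ in each chart, where $\gamma=\rho\,\Omega$ as in Proposition \ref{frame}(c). Since $\gamma^2=1$, the function $\rho$ does not vanish there. Since $\gamma^*=\gamma$ and $\Omega^*=(-1)^{p(p-1)/2}\Omega$, the function $i^{p(p-1)/2}\rho$ is real. So $i^{p(p-1)/2}\omega$ is a real volume form on $X$.
\end{proof}

\section{Final remarks}\label{sfinal}

\subsection{The metric and the spin$^c$ case}
The spaces $S_\chi$ form a smooth hermitian bundle $S$, with $\Hi=C^\infty(X,S)$ and $\cH=L^2(X,\lambda,S)$. By condition (2), $D$ is a differential operator of first order on $S$. Strong regularity is still useful for identifying its symbol.

\begin{prop}
Assume either that the triple is strongly regular, or that $p$ is even and $\cA''$ acts with multiplicity $2^{p/2}$. Then $X$ has a Riemannian metric for which $[D,a]^2=-|\mathrm d_Xa|^2$ for all real $a\in\cA$, so that $D$ is of Dirac type. In the second case $X$ is a spin$^c$ manifold.
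\end{prop}

\begin{proof}
We first give a direct proof of a fact obtained in \cite[\S5]{Co13}: for real $a$, every regular endomorphism $T$ commutes with $(da)^2$. On $\Hi$ we have $[D^2,T]=2\delta(T)|D|+\delta^2(T)$. So $\|[D^2,T]e^{isa}\xi\|=O(s)$ as $s\to\infty$, by \eqref{gauge}. But \eqref{gauge} also gives
\[
e^{-isa}[D^2,T]e^{isa}\xi=[(D+s\,da)^2,T]\xi=s^2[(da)^2,T]\xi+O(s),
\]
whence $[(da)^2,T]=0$.

Under strong regularity it follows that $(da)^2(\chi)$ is a scalar. In a chart, $da=\sum_j\partial_ja\,dx^j$, and the $dx^j(\chi)$ are self-adjoint and linearly independent. So this scalar is a positive definite quadratic form in $\mathrm d_Xa(\chi)$, depending smoothly on $\chi$. This is the metric.

In the second case, $S$ has rank $2^{p/2}$. By polarization, the self-adjoint operators $dx^jdx^k+dx^kdx^j$ commute with all the $dx^l$, hence with each other. Let $F\neq0$ be a joint eigenspace in $S_\chi$. It is invariant under the $dx^l(\chi)$, and their restrictions to $F$ are linearly independent because $\Omega(\chi)$ is invertible. So $F$ is a module over the Clifford algebra of a positive definite form on $\R^p$, and $\dim F\ge2^{p/2}$. Hence $F=S_\chi$, and we obtain the metric as before. Moreover the complex Clifford bundle is isomorphic to $\mathrm{End}(S)$. For an oriented manifold of even dimension, the existence of such a bundle $S$ is equivalent to that of a spin$^c$ structure \cite{Pl}.
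\end{proof}

\subsection{The role of the conditions}
In the proof of Theorem \ref{main}, condition (1) enters only through $\Tr\Lambda^{-p-1}<\infty$. Regularity serves only to make Lemma \ref{energy} applicable to the operators $L_j$. Of the relations imposed on $\gamma$ we use only $\gamma=\gamma^*$ and $\gamma^2=1$, so the proof also covers the weaker orientability condition of \cite{Ca}. The converse statement, that every compact oriented manifold arises from such a triple, is a separate verification for the signature operator; see \cite[Theorem 11.4]{Co13}.

\begin{thebibliography}{99}

\bibitem{AT} L.~Ambrosio and D.~Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014), 1179--1234.

\bibitem{Ca} B.~\'Ca\'ci\'c, \emph{A reconstruction theorem for almost-commutative spectral triples}, Lett. Math. Phys. 100 (2012), 181--202.

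\bibitem{Co96} A.~Connes, \emph{Gravity coupled with matter and the foundation of non-commutative geometry}, Comm. Math. Phys. 182 (1996), 155--176.

\bibitem{Co13} A.~Connes, \emph{On the spectral characterization of manifolds}, J. Noncommut. Geom. 7 (2013), 1--82. Numbering follows arXiv:0810.2088.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{FL} W.~G. Faris and R.~B. Lavine, \emph{Commutators and self-adjointness of Hamiltonian operators}, Comm. Math. Phys. 35 (1974), 39--48.

\bibitem{Ge} M.~Gerstenhaber, \emph{The cohomology structure of an associative ring}, Ann. of Math. 78 (1963), 267--288.

\bibitem{Kr} P.~Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\bibitem{Ma} P.~Malliavin, \emph{Stochastic calculus of variation and hypoelliptic operators}, Proc. Internat. Symp. on Stochastic Differential Equations (Kyoto, 1976), Wiley, 1978, 195--263.

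\bibitem{Ne} E.~Nelson, \emph{Time-ordered operator products of sharp-time quadratic forms}, J. Funct. Anal. 11 (1972), 211--219.

\bibitem{Pl} R.~J. Plymen, \emph{Strong Morita equivalence, spinors and symplectic spinors}, J. Operator Theory 16 (1986), 305--324.

\bibitem{Re} A.~Rennie, \emph{Smoothness and locality for nonunital spectral triples}, $K$-Theory 28 (2003), 127--165.

\bibitem{RV} A.~Rennie and J.~C. V\'arilly, \emph{Reconstruction of manifolds in noncommutative geometry}, arXiv:math/0610418.

\bibitem{Vo} D.~Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory 2 (1979), 3--37.

\end{thebibliography}

\end{document}
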